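\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cY}{\mathcal Y}
\newcommand{\be}{\mathbf e}
\newcommand{\sk}{\mathsf k}
\newcommand{\Dm}{\Delta_\mu}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Large data for the Ishimori system]{Large data well-posedness of the Ishimori system in the critical Sobolev space}
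\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the hyperbolic-elliptic Ishimori system with arbitrary coupling is locally well posed for all data in $\dot H^1(\R^2;\mathbb S^2)$, whatever their size or degree. Solutions are unique in the class $S\in C_t\dot H^1$, $\nabla S\in L^4_{t,x}$, and this last norm controls continuation and characterizes scattering. Data of any size are global if they are sufficiently small in $\dot B^1_{2,\infty}$. The same results hold for two-dimensional Schr\"odinger maps. The main tool is a Strichartz estimate in the Coulomb gauge, proved with a parametrix modelled on the axial gauge.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{ish}
\begin{cases}
\pa_tS=S\times\Dm S+(B\nabla\phi)\cdot\nabla S,\\
\Delta\phi=2q,\qquad q:=S\cdot(\pa_1S\times\pa_2S),\\
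S|_{t=0}=f,
\end{cases}
\end{equation}
for a spin field $S:I\times\R^2\to\mathbb S^2$. Here $\Dm=\mu_1\pa_1^2+\mu_2\pa_2^2$ with $\mu_l\in\{\pm1\}$, and $B$ is any real $2\times2$ matrix. The second equation is solved by
\[
\nabla\phi=2U,\qquad U=K*q,\qquad K(x)=\frac{x}{2\pi|x|^2},
\]
and we write $V=V[S]=2BU$. The system is invariant under $S\mapsto S(\lambda^2t,\lambda x)$, which preserves the norms of $\nabla S$ in $L^\infty_tL^2_x$ and in $L^4_{t,x}$.

Three cases should be kept in mind. For $\mu=(1,-1)$ and $B=\kappa\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ we have the model of Ishimori \cite{Ish}, which is integrable when $\kappa=1$. For $\mu=(1,-1)$ and $B=\kappa\,\mathrm{Id}$ we have the form of the system studied by Zhang and Zhou \cite{ZZ}. For $\mu=(1,1)$ and $B=0$ we have the Schr\"odinger map equation.

For the Ishimori system, Soyeur \cite{Soy} treated small smooth data. Kenig and Nahmod \cite{KN} constructed local solutions for large data in $H^\sigma$, $\sigma>3/2$, with uniqueness in $H^2$, and Wang \cite{Wang} proved local well-posedness for small data in the same range. At critical regularity, global well-posedness for small data is due to Bejenaru, Ionescu and Kenig \cite{BIK} in the integrable case and to Zhang and Zhou \cite{ZZ} for $B=\kappa\,\mathrm{Id}$, $\kappa\in\R$.

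For Schr\"odinger maps, the critical small data theorem was proved by Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT}. Smith \cite{Sm1,Sm2} obtained global regularity for smooth data that are small in $\dot B^1_{2,\infty}$ and have energy $\frac12\|\nabla f\|_{L^2}^2<4\pi$; see also Dodson \cite{Dod}. Below the same energy, Dodson and Smith \cite{DS} showed that regular solutions persist while $\sum_k\|P_k\nabla S\|_{L^4_{t,x}}^2$ is finite, and Chung and Han \cite{CH1} recently gave further criteria of this type. The restriction on the energy comes from the use of the harmonic map heat flow. For large data, Shimizu \cite{Shi} proved uniqueness at the $H^2$ level.

We remove the restriction on the size of the data from the critical theory. To our knowledge, local well-posedness for arbitrary data in $\dot H^1$ is new in each of the three cases above.

For $\sigma\ge1$ and $Q\in\mathbb S^2$ set
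\[
\cE^\sigma=\{f:\R^2\to\mathbb S^2\mid\nabla f\in H^{\sigma-1}\},\qquad
H^\sigma_Q=\{f\in\cE^\sigma\mid f-Q\in L^2\}.
\]
The metrics are $\|\nabla(f-g)\|_{H^{\sigma-1}}+\|f-g\|_{L^2(|x|<1)}$ and $\|f-g\|_{H^\sigma}$, respectively. Put $\cE=\cE^1$, and let $\cE^\infty$, $H^\infty_Q$ be the intersections over $\sigma$. Fix $\be_Q=v+iQ\times v$ with $v\perp Q$ a unit vector. On a time interval $I$ we abbreviate
\[
\|u\|_r=\|u\|_{L^r(I\times\R^2)},\qquad\|u\|_G=\|u\|_{L^\infty_tL^2_x}+\|u\|_4 .
\]
Constants may depend on $B$, but never on $I$.

\begin{definition}
A \emph{solution} on $I$ is a map $S\in C(I;\cE)$ with $\nabla S\in L^4(J\times\R^2)$ for all compact $J\subset I$, such that $\pa_tS=\mu_l\pa_l(S\times\pa_lS)+V\cdot\nabla S$ in distributions. It is \emph{smooth} if $S\in C(I;\cE^\infty)$.
\end{definition}

Repeated indices are summed. The last term makes sense since $K*$ maps $L^{4/3}(\R^2)$ to $L^4(\R^2)$.

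\begin{theorem}\label{T1}
Let $f\in\cE$ and $\sigma\ge1$.

{\rm(a)} There is a solution $S$ with datum $f$ on an open interval $(T_-,T_+)\ni0$, and every solution with this datum is a restriction of $S$. If $f$ lies in $\cE^\sigma$ or $H^\sigma_Q$, then $S$ is continuous with values in that space.

{\rm(b)} Let $f_j\to f$ in $\cE^\sigma$ and $0\in I\subset(T_-,T_+)$. If $I$ is compact, the corresponding solutions $S_j$ exist on $I$ for large $j$ and converge to $S$ in $C(I;\cE^\sigma)$. If $\|f_j-f\|_{H^\sigma}\to0$ and $\nabla S\in L^4(I\times\R^2)$, with $I$ compact or not, they exist on $I$ for large $j$ and $\sup_I\|S_j-S\|_{H^\sigma}\to0$.

{\rm(c)} If $T_+<\infty$, then $\nabla S\notin L^4([0,T_+)\times\R^2)$. On any interval $I\ni0$ on which $\|\nabla f\|_{L^2}+\|\nabla S\|_4\le M$,
\begin{equation}\label{tame}
\|S-Q\|_G\lesssim_M\|f-Q\|_{L^2},\qquad\|\nabla^nS\|_G\lesssim_{M,n}\|\nabla^nf\|_{L^2}\quad(n\ge1).
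\end{equation}

{\rm(d)} Let $f\in H^\sigma_Q$. Then $\nabla S\in L^4([0,T_+)\times\R^2)$ if and only if $T_+=\infty$ and, for some $z_+\in H^\sigma$,
\begin{equation}\label{scat}
\lim_{t\to\infty}\Big(\|\be_Q\cdot S(t)-e^{it\Dm}z_+\|_{H^\sigma}+\|Q\cdot S(t)-1\|_{H^\sigma}\Big)=0.
\end{equation}
The analogous statements hold for negative times.
\end{theorem}

\begin{theorem}\label{T2}
For every $E>0$ there is $\eps(E)>0$ such that, if $f\in\cE$ satisfies
\[
\|\nabla f\|_{L^2}\le E,\qquad\sup_{k\in\mathbb Z}\|P_k\nabla f\|_{L^2}\le\eps(E),
\]
then $S$ is global and $\|\nabla S\|_{L^4(\R\times\R^2)}\le1$. In particular \eqref{tame} holds on $\R$, and $S$ scatters in both time directions if $f\in H^\sigma_Q$.
\end{theorem}

Together with Theorem \ref{T1}(b), this contains \cite[Theorem 1.1]{ZZ}, with one smallness constant for all $\sigma$. It also admits data of arbitrarily large $\dot H^1$ norm, such as many small bumps with disjoint supports at distinct dyadic scales. Global existence and scattering do not extend to all data.

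\begin{proposition}\label{sharp}
{\rm(i)} For any $\mu$ and $B$, no $f\in H^1_Q$ of nonzero degree scatters.

{\rm(ii)} For the integrable Ishimori system there is $f\in H^\infty_Q$ with $T_+=1$.
\end{proposition}

The example in (ii) is one of the rational solutions introduced in \cite{Ish}; Taimanov \cite{Tai} found similar singularities for the Davey--Stewartson II equation. For Schr\"odinger maps, blow-up is known from \cite{MRR,Per}, and nonscattering solutions of degree zero from \cite{Wei,CH2}. We do not decide whether finite time blow-up occurs in the non-integrable hyperbolic cases.

\subsection{The modified spin model in Coulomb gauge}
We use the frame formalism of \cite{CSU,BIK,ZZ}. Let $S$ be a smooth solution. Since $I\times\R^2$ is contractible, there is a smooth unit vector field $v\perp S$, whatever the degree of $S$. With $\be=v+iS\times v$ and $\alpha=t,1,2$, define complex fields $\psi_\alpha$ and real fields $A_\alpha$ by
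\begin{equation}\label{frame}
\psi_\alpha=\be\cdot\pa_\alpha S,\qquad\pa_\alpha S=\Re(\bar\psi_\alpha\be),\qquad\pa_\alpha\be=-\psi_\alpha S-iA_\alpha\be .
\end{equation}
Write $\psi=(\psi_1,\psi_2)$ and $D_\alpha=\pa_\alpha+iA_\alpha$. Then $|\psi|=|\nabla S|$,
\begin{equation}\label{comp}
D_\alpha\psi_\beta=D_\beta\psi_\alpha,\qquad F_{\alpha\beta}:=\pa_\alpha A_\beta-\pa_\beta A_\alpha=\Im(\psi_\alpha\bar\psi_\beta),\qquad F_{12}=-q,
\end{equation}
and \eqref{ish} reads $\psi_t=i\mu_lD_l\psi_l+V\cdot\psi$. Applying $D_m$ gives
\begin{equation}\label{cov}
\mathcal D\psi_m=(\pa_mV_l-\mu_lF_{ml})\psi_l,\qquad\mathcal D:=D_t-i\mu_lD_l^2-V\cdot D .
\end{equation}

Let $\Omega$ stand for any component of $\psi,\bar\psi,U$. Let $\cR(\Omega\Omega)$ denote a linear combination of products of two such components, with products of Riesz transforms possibly applied to them. Thus $\nabla U=\cR(\Omega\Omega)$. We have
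\begin{equation}\label{Ft}
F_{tm}=\mu_l\Big(\pa_l\Re(\bar\psi_m\psi_l)-\tfrac12\pa_m|\psi_l|^2\Big)+V_lF_{lm}.
\end{equation}
The last term is a combination of the functions $qU_j=\pa_l(U_jU_l)-\frac12\pa_j|U|^2$. Hence $F_{tm}=\pa_lT_{lm}$, with $T$ quadratic in $\Omega$.

We now choose the Coulomb gauge
\[
(A_1,A_2)=(U_2,-U_1),\qquad A_t=-\Delta^{-1}\pa_l\pa_mT_{lm}.
\]
This one-form has curvature $F$. Indeed $\pa_1A_2-\pa_2A_1=-q$, while the field $\pa_tA_m-\pa_mA_t-F_{tm}\in L^2_x+L^4_x$ has zero divergence and, as $dF=0$, zero curl. So the form differs from the connection of the original frame by an exact form, and a rotation of the frame realizes it. In this gauge
\begin{equation}\label{La}
i\mathcal D=\cL_a+\cR(\Omega\Omega),\qquad\cL_a:=i\pa_t+\Dm+ia\cdot\nabla,\qquad\cL_a\psi=\cR(\Omega\Omega)\psi .
\end{equation}
Here $a=(2\mu_1A_1,2\mu_2A_2)-V=\Lambda U$ for a constant real matrix $\Lambda$. Finally, $dF=0$ gives $\pa_tq=\pa_2F_{t1}-\pa_1F_{t2}$, so there is a real function $\varphi$ with
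\begin{equation}\label{varphi}
\nabla\varphi=U,\qquad\pa_t\varphi=K_2*F_{t1}-K_1*F_{t2}=\cR(\Omega\Omega).
\end{equation}

\subsection{Outline of the proof}
The central result is Theorem \ref{lin}: the operator $\cL_a$ obeys the $L^4$ Strichartz estimate with a constant depending only on $\|\nabla S\|_G$. The difficulty is that $a$ may decay only like $|x|^{-1}$. For a wave moving in the $x_1$ direction, a phase correction replaces $a$, up to perturbative errors, by a potential bounded by the $x_2$ integral of the low frequency energy density. That density moves slowly, and the wave crosses it only once.

Interaction estimates for densities integrated over lines are due to Planchon and Vega \cite{PV}. They were applied to Schr\"odinger maps in \cite{Sm1} and, through the div-curl lemma of \cite{Zhou}, to the Ishimori system in \cite{ZZ}. Direction-dependent gauge parametrices go back to Rodnianski and Tao \cite{RT}, and we pass from smoothing to Strichartz estimates as Rodnianski and Schlag do \cite{RS}. Rough solutions are then built by regularization and frequency envelopes, in the spirit of \cite{BS,Tao,Tat}.

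Let $P_{\le k}$ be the dilates of a smooth real radial multiplier, with symbol $1$ for $|\xi|\le2^k$ and $0$ for $|\xi|\ge2^{k+1}$. Put $P_k=P_{\le k}-P_{\le k-1}$ and $P_{>k}=1-P_{\le k}$. The Littlewood--Paley and Minkowski inequalities give
\begin{equation}\label{LP}
\|u\|_G^2\lesssim\sum_k\|P_ku\|_G^2,\qquad\sum_k\|P_ku\|_{4/3}^2\lesssim\|u\|_{4/3}^2 .
\end{equation}
For $f\in\cE^\sigma$ define the $\ell^2$ sequences
\[
c_k(\sigma)=\sum_j2^{-|j-k|}2^{(\sigma-1)j}\|P_j\nabla f\|_{L^2},\qquad c_k=c_k(1).
\]
We have $\|\nabla P_{\le k}f\|_{L^\infty}\lesssim2^kc_k$ and $\|P_{>k}f\|_{L^2}\lesssim2^{-k}c_k$. Averaging over discs of radius $2^{-k}$, as in \cite{SU}, gives $|P_{\le k}f|=1+O(c_k)$. So when $c_k$ is below an absolute constant we may set
\[
\pi_kf=P_{\le k}f/|P_{\le k}f|\in\cE^\infty .
\]
Then $|\pi_kf-f|\le2|P_{>k}f|$, and Moser's inequality gives
\begin{equation}\label{moser}
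\|\nabla^n\pi_kf\|_{L^r}\lesssim_n\|\nabla^nP_{\le k}f\|_{L^r}\qquad(n\ge1,\ r=2,4).
\end{equation}
In particular $\|\nabla\pi_kf\|_{L^r}\le C_0\|\nabla f\|_{L^r}$ and, for $n\ge\sigma+1$,
\begin{equation}\label{reg}
\|\pi_kf-f\|_{L^2}\lesssim2^{-\sigma k}c_k(\sigma),\qquad\|\nabla^n\pi_kf\|_{L^2}\lesssim_n2^{(n-\sigma)k}c_k(\sigma).
\end{equation}

The next four propositions are proved in Section \ref{S4}.

\begin{proposition}[Smooth solutions]\label{PA}
Each $f\in\cE^\infty$ has a unique maximal smooth solution. It exists for $|t|\le T$, where $T>0$ depends only on a bound for $\|\nabla f\|_{H^2}$, and there $\|\nabla S(t)\|_{H^n}\le C(n,\|\nabla f\|_{H^n})$ for $n\ge2$. If $f_j\to f$ in $\cE^\infty$, the solutions converge in $C(I;\cE^\infty)$ on every compact interval $I$ in the lifespan of $S$.
\end{proposition}

\begin{proposition}[A priori bounds]\label{PB}
A smooth solution on $I\ni0$ with datum $f$ satisfies
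\begin{equation}\label{en}
\|\nabla S\|_{L^\infty_tL^2_x}^2\le\|\nabla f\|_{L^2}^2+C\|\nabla S\|_4^4 .
\end{equation}
If $\|\nabla S\|_G\le M$, then \eqref{tame} holds and, for all integers $l\ge5$,
\begin{equation}\label{disp}
\|\nabla S\|_4^4\lesssim_M2^{-l}+l^3\sup_j\|P_j\nabla S\|_4^2 .
\end{equation}
If moreover $f\in H^\infty_Q$, then $u=S-Q$ and $z=\be_Q\cdot S$ satisfy
\begin{equation}\label{free}
\|u\|_4\lesssim_M\|z\|_4,\qquad\|(i\pa_t+\Dm)z\|_{4/3}\lesssim_M\|u\|_4^2\|\nabla^2u\|_4 .
\end{equation}
\end{proposition}

Consequently a smooth solution continues as long as $\|\nabla S\|_4$ is finite. By an \emph{approximate solution} we mean a map $S'\in C(I;\cE^\infty)$ with $\pa_tS'\in L^1_{\rm loc}(I;H^n)$ for all $n$. Its \emph{error} is
\[
R=\pa_tS'-S'\times\Dm S'-V[S']\cdot\nabla S' .
\]

\begin{proposition}[Stability]\label{PC}
Let $S'$ be an approximate solution on $I\ni0$ with $\|\nabla S'\|_G\le M$, let $f\in\cE^\infty$, and suppose that
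\[
r_0=\|f-S'(0)\|_{L^2}+\|R\|_{4/3},\qquad r_2=\|\nabla^2f\|_{L^2}+\|\nabla^2S'\|_G
\]
are finite. If $r_0r_2$ is small enough depending on $M$, the smooth solution $S$ with datum $f$ exists on $I$, and
\[
\|\nabla S\|_G\le M+1,\qquad\|S-S'\|_G\lesssim_Mr_0 .
\]
\end{proposition}

\begin{proposition}[Regularization]\label{PD}
Let $S$ be any solution on a compact interval, with $\|\nabla S\|_G\le M$. For large $k$, $\pi_kS$ is an approximate solution with error $\|R\|_{4/3}\lesssim_M2^{-k}$. Moreover $2^{-k}\|\nabla^2\pi_kS\|_G\to0$ as $k\to\infty$.
\end{proposition}

We now deduce the theorems. Let $S^k$ be the smooth solution with datum $\pi_kf$.

\begin{lemma}\label{key}
For every $M$ there is $\eps_1(M)>0$ with the following property. Suppose that $\sum_{k\ge k_0}c_k^2\le\eps_1(M)^2$, and that for some $k_1\ge k_0$ the solution $S^{k_1}$ exists on $I\ni0$ with $\|\nabla S^{k_1}\|_G\le M$. Then all $S^k$, $k\ge k_0$, exist on $I$ with $\|\nabla S^k\|_G\le M+1$, and they converge to a solution $S$ with datum $f$. If $f\in\cE^\sigma$, then
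\begin{equation}\label{tail}
\|S-S^k\|_G\lesssim_M2^{-k},\qquad\||\nabla|^\sigma(S-S^k)\|_G^2\lesssim_{M,\sigma}\sum_{j\ge k}c_j(\sigma)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\|\nabla S^k\|_G\le M+1$ and that $c_k$ is small depending on $M$, and let $k'=k\pm1$. Apply Proposition \ref{PC} to $S'=S^k$ and the datum $\pi_{k'}f$. By \eqref{reg} and Proposition \ref{PB}, $r_0r_2\lesssim_Mc_k^2$. So $S^{k'}$ exists on $I$, and for $n\ge\sigma+1$,
\[
\|S^{k'}-S^k\|_G\lesssim_M2^{-\sigma k}c_k(\sigma),\qquad\|\nabla^n(S^{k'}-S^k)\|_G\lesssim_{M,n}2^{(n-\sigma)k}c_k(\sigma).
\]
Therefore
\begin{equation}\label{step}
\|P_j|\nabla|^\sigma(S^{k'}-S^k)\|_G\lesssim_{M,\sigma}2^{-|j-k|}c_k(\sigma).
\end{equation}
By \eqref{LP} and Young's inequality, the gradient of a sum of consecutive differences has $G$ norm at most $C(M)\eps_1\le1$. Induction on $|k-k_1|$ proves the first claim. Summing in the same way shows that $S^k$ converges and gives \eqref{tail}. Since $\nabla S^k\to\nabla S$ in $G$, we have $V[S^k]\to V[S]$ in $L^4_{t,x}$, and the equation passes to the limit.
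\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
\textbf{(a) Existence and uniqueness.} Put $M=C_0\|\nabla f\|_{L^2}+1$ and choose $k_0$ as in Lemma \ref{key}. On a short interval $\|\nabla S^{k_0}\|_G\le M$, so the lemma gives a local solution.

Now let $S$ be any solution with datum $f$ on a compact interval $I$, with $\|\nabla S\|_G\le M$. For large $k$, Proposition \ref{PD} allows us to apply Proposition \ref{PC} to $S'=\pi_kS$ and the datum $\pi_kf$. Hence $S^k$ exists on $I$, with
\[
\|\nabla S^k\|_G\le M':=C_0M+1,\qquad\|S^k-\pi_kS\|_G\lesssim_M2^{-k}.
\]
Thus $S=\lim S^k$, which proves uniqueness and yields a maximal solution on an open interval. Exhausting by compact intervals, we also obtain the following fact.
\begin{itemize}
\item[$(*)$] If $\|\nabla S\|_G\le M$ on an interval $I\ni0$, then the conclusions of Lemma \ref{key} hold on $I$ with $M'$ in place of $M$, and with $k_0$ depending only on $f$ and $M$.
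\end{itemize}
Persistence of regularity follows from \eqref{tail}.

\textbf{(b) Continuous dependence.} The sequences $c(1)$ and $c(\sigma)$ of $f_j$ converge in $\ell^2$, so their tails are uniformly small. Fix a large $k$. Then $\pi_kf_j\to\pi_kf$ in $\cE^\infty$. If $I$ is compact, $S_j^k\to S^k$ in $C(I;\cE^\infty)$ by $(*)$ and Proposition \ref{PA}. In the second case $\pi_kf_j-\pi_kf\to0$ in $L^2$, and Propositions \ref{PC} and \ref{PB} with interpolation give $\nabla^n(S^k_j-S^k)\to0$ in $G$ for every $n\ge0$. In either case Lemma \ref{key} applies to $f_j$ for large $j$, with the bound $M'+2$. Use \eqref{tail}, let $j\to\infty$, and then let $k\to\infty$.

\textbf{(c) The controlling norm.} By $(*)$ on compact intervals, \eqref{en} passes to the limit. So does \eqref{tame}, in view of \eqref{moser}. Suppose that $T_+<\infty$ and $\|\nabla S\|_4<\infty$ on $[0,T_+)$. Then $(*)$ applies on $[0,T_+)$. Take $k\ge k_0$ with $\sum_{j\ge k}c_j^2\le\eps_1(M'+2)^2$. The smooth solution $S^k$ continues beyond $T_+$ with $\|\nabla S^k\|_G\le M'+2$. By Lemma \ref{key}, $S$ continues too, a contradiction.

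\textbf{(d) Scattering.} Suppose $\|\nabla S\|_4<\infty$ on $[0,T_+)$, so $T_+=\infty$. Fix a large $k$ and put $u=S^k-Q$. Then $\nabla^nu\in G$ on $[0,\infty)$ for all $n\ge0$. By \eqref{free} and the Strichartz estimate for $e^{it\Dm}$, the function $e^{-it\Dm}(\be_Q\cdot u)$ converges in $L^2$, hence in every $H^n$. As $u$ is Lipschitz in $(t,x)$ and lies in $L^4_{t,x}$, we have $\|u(t)\|_{L^\infty}\to0$. So $Q\cdot u=-|u|^2/2\to0$ in every $H^n$. This is \eqref{scat} for $S^k$, and it passes to $S$ because \eqref{tail} is uniform in time.

Conversely, assume \eqref{scat} and let $E=\sup_{t\ge0}\|\nabla S(t)\|_{L^2}$. By \eqref{en} there is $M=M(E)$ such that every smooth solution $S'$ satisfies
\begin{equation}\label{ME}
\|\nabla S'(0)\|_{L^2}\le C_0E,\quad\|\nabla S'\|_4\le1\quad\Longrightarrow\quad\|\nabla S'\|_G\le M .
\end{equation}
The sequences $c(1)$ of $S(t)$ converge in $\ell^2$ as $t\to\infty$, so one $k_0$ meets the tail condition of Lemma \ref{key} for all large $t$. By dispersion, $\|P_{\le k_0}(S(t)-Q)\|_{L^\infty}\to0$, and hence
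\[
\be_Q\cdot\pi_{k_0}S(t)-e^{it\Dm}P_{\le k_0}z_+\to0\quad\text{in }L^2 .
\]
The forward free evolution of $\be_Q\cdot\pi_{k_0}S(t)$ thus has $L^4$ norm $o(1)$. Let $Q+u$ be the smooth solution with datum $\pi_{k_0}S(t)$. On any interval $[0,T]$ on which $\|\nabla u\|_4\le1$, Proposition \ref{PB} and interpolation give
\[
\|u\|_4\le o(1)+C\|u\|_4^2,\qquad\|\nabla u\|_4^2\le C\|u\|_4,\qquad C=C(E,k_0).
\]
For large $t$, continuity in $T$ shows that $u$ is forward global with $\|\nabla u\|_4\le1$. Lemma \ref{key} and uniqueness give $\nabla S\in L^4([t,\infty)\times\R^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Write $\eps=\eps(E)$. All $c_k$ are at most $3\eps$, so $\pi_kf$ is defined for every $k\in\mathbb Z$. Fix a compact interval $I\ni0$ and take $M$ from \eqref{ME}. Apply Proposition \ref{PA} to $(\pi_kf)(2^{-k}\cdot)$. It shows that $S^k$ exists for $|t|\le c(E)2^{-2k}$, with $\|\nabla S^k(t)\|_{L^4_x}\lesssim_E2^{k/2}$. So $\|\nabla S^{k_1}\|_4\le\eps$ on $I$ for some very negative $k_1$.

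Suppose that $\|\nabla S^j\|_4\le\frac12$ for $k_1\le j\le k$. The proof of \eqref{step} shows that $S^{k+1}$ exists on $I$, that $\|\nabla S^{k+1}\|_4\le\frac12+C(E)\eps\le1$, and that
\[
\sup_j\|P_j\nabla S^{k+1}\|_4\lesssim_E\eps+\sup_j\sum_i2^{-|j-i|}c_i\lesssim_E\eps .
\]
In \eqref{disp} choose first $l$ large and then $\eps$ small, depending only on $E$. This gives $\|\nabla S^{k+1}\|_4\le\frac12$. The bound therefore holds for all $k\ge k_1$, and Lemma \ref{key} transfers it to $S$. Since $I$ was arbitrary, the theorem follows.
\end{proof}

\section{Preliminaries}

In this section and the next, $S$ is a smooth solution on a compact interval $I\ni t_0$, and
\[
\|\psi\|_{L^\infty_tL^2_x}\le E,\qquad E\ge1,\qquad\eps:=\|\psi\|_4 .
\]
We call $u$ \emph{regular} if $u\in W^{1,1}(I;H^n)$ for all $n$. Let $\delta>0$ be a sufficiently small constant depending only on $B$, and fix $\lambda=2^{-m}$ with $\delta/2<\lambda E^2\le\delta$. Set
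\[
P=P_{\le-m},\qquad b=Pa,\qquad\Psi=P\psi .
\]
Constants in $\lesssim$ do not depend on $\delta$ or $E$; those in $\lesssim_E$ may depend on both.

\subsection{Bounds for the potentials}
If $\Pi$ is convolution with a Schwartz function $\sk$, then
\[
[\Pi,a\cdot\nabla]u(x)=\int\nabla\sk(y)\cdot\big(a(x-y)-a(x)\big)u(x-y)\,dy-\Pi(u\dv a)(x).
\]
Hence, uniformly over dilations of the symbol of $\Pi$,
\begin{equation}\label{comm}
\|[\Pi,a\cdot\nabla]u\|_{4/3}\lesssim\|\nabla a\|_2\|u\|_4 .
\end{equation}

\begin{lemma}\label{basic}
We have $|b|+|\nabla_{t,x}P\varphi|\lesssim\delta$ and
\begin{gather*}
\|\Omega\|_4\lesssim_E\eps,\qquad\|\nabla U\|_2+\|\pa_t\varphi\|_2+\|\curl\psi\|_2\lesssim_E\eps^2,\\
\|\cL_a\psi\|_{4/3}+\|\cL_b\Psi\|_{4/3}\lesssim_E\eps^3 .
\end{gather*}
\end{lemma}

\begin{proof}
Fractional integration gives $\|U\|_{L^4_x}\lesssim\|q\|_{L^{4/3}_x}\le\|\psi\|_{L^2_x}\|\psi\|_{L^4_x}$. The $L^2$ bounds and the bound for $\cL_a\psi$ follow from \eqref{comp}, \eqref{La} and \eqref{varphi}. For $\Psi$, use \eqref{comm} and $\|a-b\|_2\lesssim\lambda^{-1}\|\nabla a\|_2$ in
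\[
\cL_b\Psi=P\cL_a\psi-i[P,a\cdot\nabla]\psi-i(a-b)\cdot\nabla\Psi .
\]
Next, $|PK|\lesssim\lambda$ and $|\nabla PK|\lesssim\lambda^2$. Thus $|PU|\lesssim\lambda E^2$, and the terms of \eqref{Ft} that are quadratic in $\psi$ contribute $O(\lambda^2E^2)$ to $P\pa_t\varphi$. For the remaining terms we symmetrize, as in \cite{Del}. Since $K$ is odd,
\[
\Big|\int hqU\,dx\Big|=\frac12\Big|\iint(h(x)-h(y))K(x-y)q(x)q(y)\,dx\,dy\Big|\lesssim\|\nabla h\|_{L^\infty}E^4 .
\]
Taking for $h$ a translate of $PK_j$ gives a contribution $O(\lambda^2E^4)=O(\delta^2)$.
\end{proof}

From here until Theorem \ref{lin}, we assume that $\eps$ is small depending on $E$.

\subsection{Linear estimates}
Direct differentiation gives the balance law
\begin{equation}\label{bal}
\pa_t(\bar uv)+\pa_l\big[-i\mu_l(\bar u\pa_lv-v\pa_l\bar u)+b_l\bar uv\big]=(\dv b)\bar uv-i\bar u\,\cL_bv+iv\,\overline{\cL_bu}.
\end{equation}
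We measure local smoothing along all slowly moving vertical lines:
\[
\|u\|_{LE}^2=\sup_{\gamma\in C^1(I),\ |\gamma'|\le1/8}\ \int_I\int_\R|u(t,\gamma(t),x_2)|^2\,dx_2\,dt .
\]
Let $\Gamma=\{|\xi|\le2,\ \mu_1\xi_1\ge1/4\}$.

\begin{lemma}\label{LE}
If $u$ is regular and has spatial Fourier support in $\Gamma$, then
\[
\|u\|_{L^\infty_tL^2_x}^2+\|u\|_{LE}^2\lesssim_E\|u(t_0)\|_{L^2}^2+\|u\|_4\|\cL_bu\|_{4/3}+\eps^2\|u\|_4^2 .
\]
\end{lemma}

\begin{proof}
Integrating \eqref{bal} with $v=u$ bounds the first term. Take a real Schwartz function $w$ on $\R$ with $w(0)=1$ and $\hat w$ supported in $[-\frac18,\frac18]$. Let $H$ be a bounded primitive of $w^2$. Multiply \eqref{bal} by $H(x_1-\gamma(t))$ and integrate by parts. With $u_\gamma=w(x_1-\gamma(t))u$, we find that
\[
\iint\Big(2\mu_1\Im(\bar u_\gamma\pa_1u_\gamma)+(b_1-\gamma')|u_\gamma|^2\Big)dx\,dt
\]
is bounded by the right side of the lemma. On the Fourier support of $u_\gamma$ we have $\frac18\le\mu_1\xi_1\le3$. So this integral is at least $(\frac18-C\delta)\|u_\gamma\|_2^2$. Bernstein's inequality in $x_1$ bounds the trace of $u$ on $x_1=\gamma(t)$ by $\|u_\gamma\|_2$.
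\end{proof}

\subsection{Bilinear estimates}
Let $\omega(x_1)=\lambda\langle\lambda x_1\rangle^{-2}$ and define the positive function
\[
N(t,\cdot)=\omega+\omega*\int_\R|\Psi(t,\cdot,x_2)|^2dx_2
\]
of $(t,x_1)$. Since $\Psi$ is reproduced by a Schwartz kernel at scale $\lambda^{-1}$, Cauchy--Schwarz gives
\begin{equation}\label{Npt}
\int_\R\big(|\Psi|^2+\lambda^{-2}|\nabla\Psi|^2\big)dx_2\lesssim N\lesssim\delta .
\end{equation}

\begin{lemma}\label{bil}
For every $u$ and every $j<-m$,
\[
\|N^{1/2}u\|_2\lesssim_E\|u\|_{LE},\qquad\|uP_j\psi\|_2\lesssim_E2^{j/2}\|u\|_{LE}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{bal} to $|\Psi|^2$, integrate in $x_2$ and convolve with $\omega$. This gives
\[
\pa_tN+\pa_1\mathcal J=h,\qquad\|h\|_{L^1_{t,x_1}}\lesssim_E\eps^4 .
\]
From \eqref{Npt}, $\omega*\omega\lesssim\omega$ and $|\omega'|\lesssim\omega$ we obtain $|\mathcal J|\lesssim\delta N$ and $|\pa_1\mathcal J|+|\pa_1N|\lesssim N$. So the velocity $\mathcal J/N$ is Lipschitz in $x_1$ and at most $\frac18$ in size. Let $\gamma_y$ be its integral curve with $\gamma_y(t_0)=y$. Then
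\[
N(t,\gamma_y(t))\,\pa_y\gamma_y(t)\le N(t_0,y)+\int_I|h(s,\gamma_y(s))|\,\pa_y\gamma_y(s)\,ds .
\]
The right side does not depend on $t$ and has integral $\lesssim_E1$ in $y$. The change of variables $x_1=\gamma_y(t)$ proves the first bound. For the second, $P_j\psi=P_j\Psi$, so
\[
|P_j\psi(t,x)|^2\lesssim2^j\int2^j\langle2^jy\rangle^{-2}N(t,x_1-y)\,dy .
\]
Now use the first bound and the translation invariance of the $LE$ norm.
\end{proof}

\section{Estimates for the magnetic operator}

\subsection{The axial phase}
Let $\cY=L^2_{t,x}+L^{4/3}_tL^4_x+L^1_tL^\infty_x$. H\"older's inequality gives
\begin{equation}\label{Y}
\|Yu\|_{L^{4/3}_{t,x}+L^1_tL^2_x}\lesssim\|Y\|_\cY\|u\|_G .
\end{equation}
The bounds for Riesz transforms and fractional integration give
\begin{equation}\label{KY}
\|K*(\pa_lg_l+g_0)\|_\cY\lesssim\|g_1\|_2+\|g_2\|_2+\|g_0\|_{4/3}.
\end{equation}
Call a function $c(t,x)$ \emph{admissible} if $|c|\le Y+CN$ with $\|Y\|_\cY\lesssim_E\eps^2$. Write $x^\perp=(-x_2,x_1)$.

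\begin{lemma}\label{axial}
There is a real function $\tau$ such that
\[
\nabla\tau-PU^\perp,\qquad\pa_t\tau,\qquad\nabla^2\tau,\qquad|\nabla\tau|^2
\]
are admissible, and $|\tau(t,x)-\tau(s,y)|\lesssim\delta(1+|t-s|+|x-y|)$.
\end{lemma}

\begin{proof}
Define
\[
\rho=\Im(\bar\Psi_1\Psi_2),\qquad\vartheta(x)=\frac1{2\pi}\arctan\frac{x_2}{x_1},\qquad\tau=\vartheta*\rho .
\]
The bounded function $\vartheta$ has gradient $K^\perp$ off the line $x_1=0$, and jumps by $\frac12\operatorname{sgn}x_2$ across it. Hence
\begin{equation}\label{gradtau}
\nabla\tau=K^\perp*\rho+(\cI\rho,0),\qquad\cI g(x):=\frac12\int\operatorname{sgn}(x_2-y)\,g(x_1,y)\,dy .
\end{equation}
By \eqref{Npt}, $|\cI\rho|+|\cI\nabla\rho|\lesssim N$. Also $N^2\lesssim N$ and $\|\nabla K*\rho\|_2+\|K*\rho\|_4^2\lesssim_E\eps^2$. So $\nabla^2\tau$ and $|\nabla\tau|^2$ are admissible.

Take the Hodge decomposition $\psi-\Psi=\nabla\zeta+r$, with $\zeta=\Delta^{-1}\dv(\psi-\Psi)$. All frequencies here are at least $\lambda$, so $\|\zeta\|_4\lesssim_E\eps$ and $\|r\|_2\lesssim_E\|\curl\psi\|_2\lesssim_E\eps^2$. With $\Theta=(\psi+\Psi)/2$,
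\[
q-\rho=\Im\big(\overline{(\psi-\Psi)}\wedge\Theta\big)=\Im\big(\curl(\bar\zeta\Theta)-\bar\zeta\curl\Theta+\bar r\wedge\Theta\big).
\]
Thus \eqref{KY} gives $\|U-K*\rho\|_\cY\lesssim_E\eps^2$. Since also $\|U-PU\|_2\lesssim_E\eps^2$, the field $\nabla\tau-PU^\perp$ is admissible.

By \eqref{bal}, $\pa_t\rho+\dv X=h$, where $\|h\|_1\lesssim_E\eps^4$ and, without summation in $l$,
\[
X_l=-\mu_l\Re(\bar\Psi_1\pa_l\Psi_2-\bar\Psi_2\pa_l\Psi_1)+b_l\rho .
\]
Therefore
\begin{equation}\label{dttau}
\pa_t\tau=-K^\perp_l*X_l-\cI X_1+\vartheta*h .
\end{equation}
Here $|\cI X_1|\lesssim\delta N$ and $\|\vartheta*h\|_{L^1_tL^\infty_x}\lesssim_E\eps^4$. Moreover
\[
\bar\Psi_1\pa_l\Psi_2-\bar\Psi_2\pa_l\Psi_1=\pa_2(\bar\Psi_1\Psi_l)-\pa_1(\bar\Psi_2\Psi_l)+O(|\Psi||\curl\Psi|).
\]
So \eqref{KY} gives $\|K*X_l\|_\cY\lesssim_E\eps^2$, and $\pa_t\tau$ is admissible.

Finally, $\rho$ and $X$ have frequencies $O(\lambda)$ and $L^1_x$ norms $O(E^2)$, so $|K*\rho|+|K*X_l|\lesssim\delta$. Every term of \eqref{gradtau} and \eqref{dttau} is thus $O(\delta)$ pointwise, except $\vartheta*h$, which is $O(\delta)$ in $L^1_tL^\infty_x$. This proves the last claim.
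\end{proof}

\subsection{The parametrix}
Let $p(\xi)=\mu_l\xi_l^2$. For $\xi\ne0$ define smooth real functions $\alpha,\beta$ by $\alpha\nabla p-\beta(\nabla p)^\perp=-\Lambda^T\xi$. Equivalently,
\[
\nabla p(\xi)\cdot(\alpha Z+\beta Z^\perp)+\Lambda Z\cdot\xi=0\qquad\text{for all }Z\in\R^2 .
\]
Set
\[
\theta=\alpha(\xi)P\varphi(t,x)+\beta(\xi)\tau(t,x),\qquad\Phi=x\cdot\xi-tp(\xi)+\theta .
\]
For smooth $\chi$ compactly supported in $\Gamma'=\{|\xi|<3,\ \mu_1\xi_1>1/8\}$, let
\[
W_\chi(t)g(x)=\frac1{2\pi}\int e^{i\Phi(t,x,\xi)}\chi(\xi)g(\xi)\,d\xi .
\]
Fix a real $\chi_0$ of this kind, equal to $1$ on $\Gamma$, and write $W=W_{\chi_0}$. Since $b=\Lambda PU$,
\[
e^{-i\Phi}\cL_be^{i\Phi}=-\pa_t\theta+i\Dm\theta-p(\nabla_x\theta)-b\cdot\nabla_x\theta-\beta\,\nabla p(\xi)\cdot(\nabla\tau-PU^\perp).
\]
By Lemmas \ref{basic} and \ref{axial}, this yields a finite expansion
\begin{equation}\label{err}
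\cL_bWg=\sum_\nu h_\nu W_{\chi_\nu}g,
\end{equation}
with admissible $h_\nu(t,x)$ and with amplitudes $\chi_\nu$ that do not depend on $S$.

\begin{lemma}\label{W}
For each $\chi$ as above,
\[
\|W_\chi g\|_G+\|W_\chi g\|_{LE}\lesssim_\chi\|g\|_{L^2}.
\]
Moreover $\|W(t)W(t)^*-\chi_0^2(-i\nabla)\|_{L^4_x\to L^4_x}\lesssim\delta$.
\end{lemma}

\begin{proof}
The kernel of $W_\chi(t)W_\chi(s)^*$ is
\[
\mathcal K=\frac1{4\pi^2}\int e^{i[(x-y)\cdot\xi-(t-s)p(\xi)+d_1\alpha(\xi)+d_2\beta(\xi)]}|\chi(\xi)|^2d\xi .
\]
Here $d_1,d_2$ are the increments of $P\varphi$ and $\tau$ from $(s,y)$ to $(t,x)$. With $\ell=|t-s|+|x-y|$, they are $O(\delta(1+\ell))$. On $\Gamma'$ we have $|\nabla p|\le6$ and $\pa_1p\ge\frac14$. Suppose that
\[
|x-y|\ge10|t-s|\qquad\text{or}\qquad|x_1-y_1|\le|t-s|/8 .
\]
For $\ell\ge1$ the phase then has gradient $\gtrsim\ell$ and all derivatives $O(\ell)$. Integration by parts gives
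\begin{equation}\label{ns}
|\mathcal K|\lesssim\langle\ell\rangle^{-4}.
\end{equation}
Schur's test at $t=s$ gives the $L^\infty_tL^2_x$ bound. Schur's test on the surface $x_1=\gamma(t)$, $y_1=\gamma(s)$ gives the $LE$ bound.

If $|x-y|\le10|t-s|$ and $|t-s|\ge1$, the phase divided by $t-s$ has bounded derivatives, and its Hessian is $-2\operatorname{diag}(\mu_1,\mu_2)+O(\delta)$. Stationary phase gives $|\mathcal K|\lesssim|t-s|^{-1}$, which therefore holds in all cases. By interpolation, $W_\chi(t)W_\chi(s)^*$ maps $L^{4/3}_x$ to $L^4_x$ with norm $O(|t-s|^{-1/2})$. Fractional integration in time gives the $L^4$ bound.

For the last claim take $t=s$, replace $(d_1,d_2)$ by $r(d_1,d_2)$, and differentiate in $r\in[0,1]$. The proof of \eqref{ns} shows that the kernel changes by $O(\delta\langle x-y\rangle^{-3})$, which is integrable.
\end{proof}

\begin{proposition}\label{unit}
If $u$ is regular and has Fourier support in $\Gamma$, then
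\[
\|u\|_G+\|u\|_{LE}\lesssim_E\|u(t_0)\|_{L^2}+\|\cL_bu\|_{4/3}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{W}, $\|u\|_4\le2\|W(t)W(t)^*u(t)\|_4$. Integrate \eqref{bal} in $x$ for the pair $(Wg,u)$ and use \eqref{err}. This gives
\[
\frac d{dt}W^*u=W^*\big((\dv b)u-i\cL_bu\big)+i\sum_\nu W_{\chi_\nu}^*(\bar h_\nu u).
\]
By Lemmas \ref{W} and \ref{bil} and duality, the operator
\[
F\longmapsto W(t)\int_IW_\chi(s)^*F(s)\,ds
\]
is bounded into $L^4_{t,x}$ from $L^{4/3}_{t,x}$, from $L^1_tL^2_x$ and from $N^{1/2}L^2_{t,x}$, with norm $\lesssim_E1$. The Christ--Kiselev lemma \cite{CK} states that an integral operator bounded from $L^r(I;X_1)$ to $L^4(I;X_2)$, with $r<4$ and Banach spaces $X_i$, stays bounded when the integral is restricted to $s$ between $t_0$ and $t$. It applies in all three cases. Split each $\bar h_\nu u$ according to the definition of admissibility, and use \eqref{Y} and Lemma \ref{bil}. We obtain
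\[
\|u\|_4\lesssim_E\|u(t_0)\|_{L^2}+\|\cL_bu\|_{4/3}+\eps^2\|u\|_G+\|u\|_{LE}.
\]
The last term has no small factor, but Lemma \ref{LE} bounds it independently. Thus
\[
\|u\|_G+\|u\|_{LE}\lesssim_E\|u(t_0)\|_{L^2}+\|\cL_bu\|_{4/3}+\|u\|_4^{1/2}\|\cL_bu\|_{4/3}^{1/2}+\eps\|u\|_G .
\]
Young's inequality and the smallness of $\eps$ finish the proof.
\end{proof}

\subsection{The Strichartz estimate}
We now drop the smallness of $\|\psi\|_4$.

\begin{theorem}\label{lin}
Let $S$ be a smooth solution on a compact interval $I\ni t_0$, with $\|\nabla S\|_G\le M$. Every regular $u$ satisfies
\[
\|u\|_G^2+\sum_k\Big(\|P_ku\|_G^2+\sup_{j\le k}2^{k-j}\|P_j\psi\,P_ku\|_2^2\Big)\lesssim_M\|u(t_0)\|_{L^2}^2+\|\cL_au\|_{4/3}^2 .
\]
\end{theorem}

\begin{proof}
Take $E=M+1$. By dividing $I$ into $O_M(1)$ intervals, we may assume that $\eps$ is small depending on $E$. Split $P_0$ into four smooth multipliers supported where $\pm\xi_1\ge\frac14$ or $\pm\xi_2\ge\frac14$, and let $\Pi_k$ be the dilate of one of them to frequency $2^k$. Put $b_k=P_{\le k-m}a$ and $\tilde u_k=\sum_{|j-k|\le3}P_ju$. Then
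\begin{align*}
\cL_{b_k}\Pi_ku={}&\Pi_k\cL_au-i[\Pi_k,b_k\cdot\nabla]\tilde u_k-i\Pi_k\dv\big((a-b_k)u\big)\\
&+i\Pi_k(u\dv a)-i\Pi_k(\tilde u_k\dv b_k).
\end{align*}
Plancherel's theorem gives $\sum_k2^{2k}\|a-b_k\|_2^2\lesssim_E\|\nabla a\|_2^2$. With \eqref{LP} and \eqref{comm}, it follows that
\[
\sum_k\|\cL_{b_k}\Pi_ku\|_{4/3}^2\lesssim_E\|\cL_au\|_{4/3}^2+\eps^4\sum_k\|P_ku\|_G^2 .
\]
The last sum is finite because $u$ is regular.

A rotation by a multiple of $\pi/2$ only permutes $\mu$ and conjugates $B$. After such a rotation and a rescaling, Proposition \ref{unit} and Lemma \ref{bil} apply to $\Pi_ku$. For $k-m\le j\le k$ we use H\"older's inequality in place of Lemma \ref{bil}. Sum the squares over $k$ and the four multipliers, and absorb the last term above.
\end{proof}

\section{Estimates for the Ishimori equation}\label{S4}

We may work on compact intervals, since the constants do not depend on them. We use Theorem \ref{lin} in the following form. Suppose that $\|g\|_4\le C(M)$ and that on every subinterval
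\begin{equation}\label{abs}
\|\cL_au\|_{4/3}\le C(M)\|g\|_4^2\|u\|_4+r .
\end{equation}
Then $\|u\|_G\lesssim_M\|u(0)\|_{L^2}+r$. To see this, divide $I$ into $O_M(1)$ intervals on which the first term on the right can be absorbed, and iterate.

\subsection{The equation for a difference}
For two maps $S,S'$ put $\eta=S'-S$ and $H=S+s\eta$. Differentiating $\det(H,\pa_1H,\pa_2H)$ in $s$ gives
\[
q[S']-q[S]=\int_0^1\Big(3\det(\eta,\pa_1H,\pa_2H)+\pa_1\det(H,\eta,\pa_2H)+\pa_2\det(H,\pa_1H,\eta)\Big)ds .
\]
By mollification this holds for maps in $\cE$. Hence, if $g=|\nabla S|+|\nabla S'|$ and $\|g\|_G\lesssim_M1$, the estimates used in \eqref{Y} and \eqref{KY} give
\begin{equation}\label{dV}
\|(V[S']-V[S])\cdot\nabla S'\|_{4/3}\lesssim_M\|g\|_4^2\|\eta\|_4 .
\end{equation}

Now let $S$ be a smooth solution with Coulomb frame $\be$, and let $S'$ be an approximate solution. Put $z=\be\cdot S'=\be\cdot\eta$. By \eqref{frame},
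\[
D_\alpha z=\be\cdot\pa_\alpha S'-(S\cdot S')\psi_\alpha .
\]
Differentiate again, and use $\be\cdot(S\times X)=i\be\cdot X$ and the formula for $\psi_t$. The result is
\begin{equation}\label{dz}
\begin{aligned}
\mathcal Dz={}&\be\cdot\big(\eta\times\Dm S'+(V[S']-V[S])\cdot\nabla S'+R\big)\\
&+i\mu_l(2S\cdot\pa_lS'+S'\cdot\pa_lS)\psi_l .
\end{aligned}
\end{equation}
The second line is $O(|\eta|g^2)$, as both maps have unit length. The cross product of two vectors orthogonal to $S$ is orthogonal to $\be$. Also $S\cdot\eta=-|\eta|^2/2$ and $S\cdot\Dm S'=-\mu_l|\pa_lS'|^2-\eta\cdot\Dm S'$. Therefore
\[
|\be\cdot(\eta\times\Dm S')|\lesssim|S\cdot\eta||\Dm S'|+|\eta||S\cdot\Dm S'|\lesssim|\eta|^2|\nabla^2S'|+|\eta|g^2 .
\]
With \eqref{La} and \eqref{dV}, we obtain on every subinterval
\begin{equation}\label{diff}
\|\cL_az\|_{4/3}\lesssim_M\|g\|_4^2\|\eta\|_4+\|\eta\|_4^2\|\nabla^2S'\|_4+\|R\|_{4/3}.
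\end{equation}

\subsection{A priori bounds}
\begin{proof}[Proof of Proposition \ref{PB}]
Equation \eqref{cov} gives
\begin{equation}\label{loc}
\pa_t|\psi|^2+\pa_l\big(2\mu_l\Im(\bar\psi\cdot D_l\psi)-V_l|\psi|^2\big)=O\big((|\psi|^2+|\nabla V|)|\psi|^2\big).
\end{equation}
Since $\|\nabla V\|_2\lesssim\|\psi\|_4^2$, this proves \eqref{en}. Assume from now on that $\|\nabla S\|_G\le M$.

\textbf{Higher derivatives.} The Leibniz rule and the Gagliardo--Nirenberg inequality give
\[
\|\nabla^nU\|_{L^4_x}\lesssim\|\nabla^nq\|_{L^{4/3}_x}\lesssim_n\|\psi\|_{L^2_x}\|\nabla^n\psi\|_{L^4_x}.
\]
Differentiate \eqref{La}, recall that $\nabla a=\cR(\Omega\Omega)$, and interpolate the intermediate derivatives in $L^4$. This yields
\[
\|\cL_a\nabla^n\psi\|_{4/3}\lesssim_{M,n}\|\psi\|_4^2\|\nabla^n\psi\|_4 .
\]
By \eqref{abs}, $\|\nabla^n\psi\|_G\lesssim_{M,n}\|\nabla^n\psi(0)\|_{L^2}$ for $n\ge0$.

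It remains to compare $\nabla^n\psi$ with $\nabla^{n+1}S$ in $L^r_x$, for $r=2,4$ and $n\ge1$. Each $Z\in\{\psi,\bar\psi,\nabla S,U\}$ satisfies $|P_{\le k}Z|\lesssim_M2^k$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator. Splitting at frequency $2^k$, we get for $j<n$
\[
|\nabla^jZ|\lesssim_{M,n}\inf_k\big(2^{(j+1)k}+2^{(j-n)k}\mathcal M\nabla^nZ\big)\lesssim_n(\mathcal M\nabla^nZ)^{\frac{j+1}{n+1}} .
\]
So a product $\prod_i\nabla^{j_i}Z_i$ with $\sum_i(j_i+1)=n+1$ has $L^r_x$ norm $\lesssim_{M,n}\max_i\|\nabla^nZ_i\|_{L^r_x}$. The function $\nabla^{n-1}q$ is a sum of such products with bounded coefficients, either in $\psi,\bar\psi$ alone or in $\nabla S$ alone. Hence $\|\nabla^nU\|_{L^r_x}$ is controlled by each of $\|\nabla^n\psi\|_{L^r_x}$ and $\|\nabla^{n+1}S\|_{L^r_x}$. By \eqref{frame}, $\nabla^n\psi$ is such a sum in $(\nabla S,U)$, and $\nabla^{n+1}S$ is such a sum in $(\psi,\bar\psi,U)$. The two norms are therefore comparable, which proves the second half of \eqref{tame}.

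\textbf{The bound for $S-Q$.} Let $f\in H_Q^\infty$ and take $S'=Q$ in \eqref{dz}. Then $|z|=|Q\times S|$ and $\mathcal Dz=i\mu_l\Re(\bar\psi_lz)\psi_l$. By \eqref{abs}, $\|Q\times S\|_G\lesssim_M\|f-Q\|_{L^2}$. We claim that
\begin{equation}\label{cap}
\|S-Q\|_{L^r_x}\lesssim_M\|Q\times S\|_{L^r_x},\qquad r=2,4 .
\end{equation}
Where $Q\cdot S\ge0$, this holds pointwise. The function $\zeta=\min(1,(1-2Q\cdot S)_+)$ is integrable and satisfies $|\nabla\zeta|\lesssim|Q\times S|^{r/2}|\nabla S|$. By Sobolev's inequality,
\[
|\{Q\cdot S<0\}|\le\|\zeta\|_{L^2_x}^2\lesssim\|\nabla\zeta\|_{L^1_x}^2\lesssim M^2\|Q\times S\|_{L^r_x}^r .
\]
This proves \eqref{cap}, and with it \eqref{tame} and the first bound in \eqref{free}. The second bound in \eqref{free} is \eqref{diff} for the pair $(Q,S)$, combined with $\|\nabla u\|_4^2\lesssim\|u\|_4\|\nabla^2u\|_4$.

\textbf{The refined $L^4$ bound.} Apply Theorem \ref{lin} to $u=\psi$. Use the square function, and separate the terms with $k-j>l$ from the rest. This gives
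\[
\|\psi\|_4^4\lesssim\sum_{j\le k}\big\||P_j\psi||P_k\psi|\big\|_2^2\lesssim_M2^{-l}+l\sup_j\|P_j\psi\|_4^2 .
\]
By scaling, it suffices to estimate $P_0\psi=P_0(\be\cdot\nabla S)$. We have $\|\nabla\be\|_4\lesssim_M1$. For the low frequencies of $S$,
\[
\|P_0(\be\cdot\nabla P_{\le-l}S)\|_4\lesssim\|P_{>-4}\be\|_4\|\nabla P_{\le-l}S\|_\infty\lesssim_M2^{-l}.
\]
For the high frequencies, the product rule and Bernstein's inequality give
\[
\|P_0(\be\cdot\nabla P_{>l}S)\|_4\lesssim\|P_{>l}S\|_4+\|\nabla\be\|_4\|P_{>l}S\|_{L^\infty_tL^2_x}\lesssim_M2^{-l}.
\]
The remaining frequencies contribute $O(l\sup_j\|P_j\nabla S\|_4)$. This proves \eqref{disp}.
\end{proof}

\subsection{Smooth solutions and stability}
\begin{proof}[Proof of Propositions \ref{PA} and \ref{PC}]
\textbf{Existence.} We use the parabolic approximation of Ding and Wang \cite{DW}, adding $\nu(\Delta S+|\nabla S|^2S)$, $0<\nu\le1$, to the right side of \eqref{ish}. The system becomes strongly parabolic, and $S\mapsto V[S]\cdot\nabla S$ is smooth from $f+H^n$ to $H^{n-1}$ for $n\ge3$. The standard parabolic theory gives a solution in $f+C_tH^\infty$, which persists while its Sobolev norms are bounded. It has unit length, because $|S|^2-1$ solves a linear heat equation with zero data.

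In any frame, \eqref{cov} holds with $i\mu_lD_l^2$ replaced by $(\nu+i\mu_l)D_l^2$ and with further cubic terms. We have $[D_l,D_m]=iF_{lm}$ and
\[
[D_t-V\cdot D,D_m]=\pa_mV\cdot D+i\Im\big((\nu+i\mu_l)\bar\psi_mD_l\psi_l\big).
\]
Commuting with $D^n$, we obtain, uniformly in $\nu$ and with all norms in $L^2_x$,
\[
\frac d{dt}\|D^n\psi\|\lesssim_n\sum_{i+j+k=n}\big\||D^i\psi||D^j\psi||D^k\psi|\big\|+\sum_{i+j=n}\big\||\nabla^{i+1}V||D^j\psi|\big\| .
\]
Let $y_n=\sum_{j\le n}\|D^j\psi\|_{L^2_x}$. The inequality $|\nabla|h||\le|Dh|$ and Sobolev embedding give $\|D^j\psi\|_{L^4_x\cap L^6_x}\lesssim y_{j+1}$ and $\|\psi\|_{L^\infty_x}\lesssim y_2$. Also $\|\nabla V\|_{H^n}\lesssim\|q\|_{H^n}$. Hence
\[
y_2'\lesssim y_2^3,\qquad y_n'\lesssim_ny_{n-1}^2y_n\quad(n\ge3).
\]
Expanding the covariant derivatives shows that $y_n$ and $\|\nabla S\|_{H^n}$ bound each other polynomially. So the bounds of Proposition \ref{PA} hold uniformly in $\nu$. Along a sequence $\nu\to0$ the solutions converge locally uniformly with their spatial derivatives. So do the velocities, since $q$ is bounded in $L^1_x\cap L^\infty_x$. The limit solves \eqref{ish} and has $\pa_tS\in L^\infty_tH^n$ for all $n$, so it is a smooth solution. Negative times follow on replacing $(\mu,B)$ by $(-\mu,-B)$.

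\textbf{Stability.} In the setting of Proposition \ref{PC}, let $S$ be any smooth solution with datum $f$, and put $\eta=S'-S$. Consider an interval around $0$ on which
\[
\|\nabla S\|_G\le M+1,\qquad\|\eta\|_\infty\le1 .
\]
There $|z|\sim|\eta|$, so \eqref{diff} and \eqref{abs} give $\|\eta\|_G\le C_1(r_0+r_2\|\eta\|_G^2)$ with $C_1=C_1(M)$. Add the third assumption $C_1r_2\|\eta\|_G\le\frac12$. Then $\|\eta\|_G\le2C_1r_0$. Proposition \ref{PB} gives $\|\nabla^2\eta\|_G\lesssim_Mr_2$, and by interpolation
\[
\|\nabla\eta\|_G+\|\eta\|_\infty\lesssim_M(r_0r_2)^{1/2}.
\]
For small $r_0r_2$, all three assumptions hold strictly at $t=0$ and are strictly improved by these bounds. By continuity and the continuation criterion, $S$ extends to $I$ with these bounds. This proves Proposition \ref{PC}. The case $r_0=0$ gives uniqueness of smooth solutions.

\textbf{Continuity in $\cE^\infty$.} Let $f_j\to f$ in $\cE^\infty$. On a common short interval, the uniform bounds and uniqueness show that $S_j\to S$ locally uniformly with all spatial derivatives. Multiply \eqref{loc} by a cutoff to $|x|>r$ and apply Gr\"onwall's inequality. Uniformly in $j$ and $t$,
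\[
\int_{|x|>2r}|\nabla S_j(t)|^2dx\le C\int_{|x|>r}|\nabla f_j|^2dx+\frac Cr .
\]
So $S_j\to S$ in $C_t\cE$, and by interpolation in $C_t\cE^\infty$. Finitely many repetitions cover $I$.
\end{proof}

\subsection{Regularization of rough solutions}
\begin{proof}[Proof of Proposition \ref{PD}]
The set $\{\nabla S(t):t\in I\}$ is compact in $L^2$. So the numbers $c_k$ of $S(t)$ tend to zero uniformly in $t$, and $\pi_kS$ is defined for large $k$. The same compactness, $\nabla S\in L^4_{t,x}$ and \eqref{moser} give $2^{-k}\|\nabla^2\pi_kS\|_G\to0$. The equation gives $\pa_tP_{\le k}S\in L^2_tH^n$ for all $n$.

By scaling, it remains to prove $\|R\|_{4/3}\lesssim_M1$ when $k=0$. Let $\sk$ be the kernel of $P_{\le0}$, and put
\[
u=\sk*S,\qquad S'=u/|u|,\qquad\eta_y(x)=S(x-y)-S'(x).
\]
Since $S'(x)$ is the point of $\mathbb S^2$ nearest to $u(x)$, we have $|\eta_y(x)|\le2|S(x-y)-u(x)|$. Hence $\|\eta_y\|_4\lesssim\langle y\rangle M$. Convolving the equation with $\sk$ gives
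\[
\pa_tu=S'\times\Dm u+V\cdot\nabla u+R_1+R_2,
\]
where
\begin{align*}
R_1&=\mu_l\int\pa_l\sk(y)\,\eta_y(x)\times\pa_lS(x-y)\,dy,\\
R_2&=\int\sk(y)\big(V(x-y)-V(x)\big)\cdot\nabla S(x-y)\,dy .
\end{align*}
Let $\top$ denote projection onto the plane orthogonal to $S'$. Since $\pa_\alpha S'=|u|^{-1}(\pa_\alpha u)^\top$,
\[
R=|u|^{-1}\big(R_1^\top+R_2^\top+2\mu_l\,\pa_l|u|\;S'\times\pa_lS'\big)+(V[S]-V[S'])\cdot\nabla S' .
\]
The last term is bounded by \eqref{dV}, and $\|R_2\|_{4/3}\lesssim\|\nabla V\|_2\|\nabla S\|_4$. For the other two terms we use
\[
S'\cdot\eta_y=-\tfrac12|\eta_y|^2,\qquad S'(x)\cdot\pa_lS(x-y)=-\eta_y(x)\cdot\pa_lS(x-y).
\]
These give
\[
|R_1^\top|\lesssim\int|\nabla\sk(y)||\eta_y|^2|\nabla S(x-y)|\,dy,\qquad\pa_l|u|=-\frac12\int\pa_l\sk(y)|\eta_y|^2dy .
\]
Both terms are thus cubic in quantities bounded in $L^4_{t,x}$, and the bound follows.
\end{proof}

\subsection{Obstructions to scattering}
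\begin{proof}[Proof of Proposition \ref{sharp}]
(i) Suppose $S$ scatters. The proof of Theorem \ref{T1}(d) shows that $S^k(t)\to Q$ uniformly for each large $k$, so $S^k(t)$ has degree zero for large $t$. The degree $\frac1{4\pi}\int q\,dx$ is constant in time and continuous on $H^1_Q$. Hence $f$ has degree zero.

(ii) Let $\mu=(1,-1)$, $V=(\pa_2\phi,\pa_1\phi)$ and $Q=(0,0,1)$. In the coordinate $\zeta=(S_1+iS_2)/(1+S_3)$ the equation is
\[
\pa_t\zeta=i\Big(\Dm\zeta-\frac{2\bar\zeta}{1+|\zeta|^2}\,\mu_l(\pa_l\zeta)^2\Big)+V\cdot\nabla\zeta .
\]
Take $\zeta=g/h$, with $g,h$ coprime polynomials in $w=x_1+ix_2$, and let primes denote $\pa_w$. Then $\phi=2\log(|g|^2+|h|^2)$ and
\[
V\cdot\nabla\zeta=2i\,\pa_w\phi\,\zeta'=4i\Big(\frac{\bar\zeta\zeta'}{1+|\zeta|^2}+\frac{h'}h\Big)\zeta' .
\]
The equation reduces to
\[
\pa_t\zeta=2i\Big(\zeta''+2\frac{h'}h\zeta'\Big)=2i\,\frac{g''h-gh''}{h^2}.
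\]
It holds whenever $\pa_tg=2ig''$ and $\pa_th=2ih''$. Choose
\[
g=w,\qquad h=w^3+w^2+4i(t-1)(3w+1).
\]
For $t<1$ these are coprime and $\zeta=O(|w|^{-2})$ at infinity. So $S$ is a smooth solution in $H^\infty_Q$, of degree $3$, with $\|\nabla S(t)\|_{L^2}^2=24\pi$. As $t\to1$, $\zeta$ converges almost everywhere to $1/(w^2+w)$, for which $\|\nabla S\|_{L^2}^2=16\pi$. Thus $S(t)$ has no limit in $\cE$, and $T_+=1$.
\end{proof}

\end{document}
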